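\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbH}{\mathbb H}
\renewcommand{\H}{\mathrm H}
\newcommand{\HC}{\mathcal{HC}}
\newcommand{\fr}{\mathfrak}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frp}{\mathfrak p}
\newcommand{\G}{G_\R}
\newcommand{\K}{K_\R}
\newcommand{\M}{M_\R}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Wh}{Wh}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

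\title[Functors for spherical unitary representations]{Functors for spherical unitary representations of arbitrary real reductive groups and affine Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ciubotaru and Trapa constructed, for four families of classical real groups, exact functors from Harish-Chandra modules to graded affine Hecke algebra modules which respect spherical principal series, irreducible spherical modules, and unitarity. We find the exact range of validity of their theorem. A functor with the first two properties exists for every real reductive group. It preserves the unitarity of spherical modules if and only if no simple factor is complex outside type A, $\fr{sp}(p,q)$ with $p,q\ge2$, $\fr{so}^*(2n)$ with $n=5$ or $n\ge7$, $\fr e_{6(-14)}$, or $\fr e_{8(-24)}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper decides for which real reductive groups the spherical unitary dual embeds, by means of an exact functor, in that of the associated graded affine Hecke algebra. Ciubotaru and Trapa \cite{CT} obtained such functors for $GL(n,\R)$, $U(p,q)$, $Sp(2n,\R)$ and $O(p,q)$, and raised the problem of treating the other classical groups and the exceptional groups.

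Let $\G$ be an open subgroup of the group of real points of a connected reductive algebraic group. Write $\K$ for a maximal compact subgroup, $\HC(\G)$ for the category of Harish-Chandra modules of finite length, and $\H=\H(\G)$ for the graded Hecke algebra of Section \ref{s:H}. Let $X^\R(\nu)$ and $X(\nu)$ be the spherical principal series of $\G$ and $\H$, with irreducible spherical subquotients $\ol X^\R(\nu)$ and $\ol X(\nu)$. We call $\nu$ dominant if its real part is. The inclusion in question is
\begin{equation}\tag{U}
\ol X^\R(\nu)\text{ is unitary}\ \Longrightarrow\ \ol X(\nu)\text{ is unitary}.
\end{equation}

\begin{theorem}\label{t:main}
For every $\G$ there is an exact functor $F:\HC(\G)\to\H\text{-mod}$ such that
\begin{enumerate}
\item $F(X^\R(\nu))\simeq X(\nu)$ for all dominant $\nu$;
\item $F$ takes irreducible spherical modules to irreducible spherical modules, and Hermitian ones to Hermitian ones.
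\end{enumerate}
Moreover the following are equivalent.
\begin{enumerate}
\item[(a)] Some exact functor satisfying (1) and (2), defined at least on the subquotients of spherical principal series, preserves the unitarity of irreducible spherical modules.
\item[(b)] Every such functor does so; that is, (U) holds for all $\nu$.
\item[(c)] No simple factor of $\frg_\R$ is a complex Lie algebra of type other than A, or one of
\[
\fr{sp}(p,q)\ \ (p,q\ge2),\qquad \fr{so}^*(2n)\ \ (n=5\text{ or }n\ge7),\qquad \fr e_{6(-14)},\qquad \fr e_{8(-24)}.
\]
\end{enumerate}
\end{theorem}

Thus the conclusions of the main theorem of \cite{CT} hold for ten of the twelve noncompact real forms of the exceptional Lie algebras, and no construction can give them for the other two.

The functor of Theorem \ref{t:main} is assembled one central character at a time and depends on choices. We assert nothing about its effect on nonspherical unitary modules. The functors of \cite{CT} have the more rigid form $X\mapsto(X\otimes E)^{\K}$, with the Weyl group acting through $E$. That form is impossible in general, even when (c) holds (Remark \ref{r:G2}), but it is available in the following new cases.

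\begin{theorem}\label{t:explicit}
Let $\frg_\R$ be $\fr{sp}(n,1)$, $\fr f_{4(-20)}$, $\fr{sl}(3,\bbH)$ or $\fr e_{6(-26)}$. Put $E=\C\oplus\frp$ in the first two cases and $E=\C\oplus\frp\oplus\frp\oplus\wedge^2\frp$ in the last two. On subquotients of finite sums of spherical principal series, $X\mapsto(X\otimes E)^{\K}$ is an exact functor to $\H$-mod. It satisfies (1) for all $\nu$, satisfies (2), and takes every unitary module to a unitary module.
\end{theorem}

Several cases of (U) were known. For split groups it follows from work of Barbasch and Barbasch--Ciubotaru on relevant $W$-types and petite $K$-types; see \cite{Ba3} and \cite[\S1.7]{BCP}. For general linear groups it follows from the classifications of Vogan and Tadi\'c, and Chan and Wong \cite{CW} found a functor for $GL(n,\C)$. Oda \cite{O2} constructed functors in the opposite direction for all groups. It was also known that the two unitary duals need not agree for nonsplit groups \cite[\S1.7]{BCP}; the representations which violate (U) for complex groups come from the classifications of Duflo and Barbasch.

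The main new work concerns the remaining nonsplit groups. For $\fr e_{6(2)}$ and $\fr e_{7(-5)}$ we transfer positivity on seventeen of the twenty-five $W$-types, and reach the other eight through an analogue of Kuga's lemma (Section \ref{s:pos}). For $\fr{so}^*(2n)$, $\fr e_{6(-14)}$ and $\fr e_{8(-24)}$ we use associated cycles to find a degenerate complementary series which is longer for $\G$ than for $\H$ (Section \ref{s:neg}).

\section{Spherical modules and Weyl group types}

Here we fix notation and collect the known tools for comparing Hermitian forms on the two sides. The modules $X^\R(\nu)$ and $\ol X^\R(\nu)$ restrict to their namesakes for the identity component, so we take $\G$ connected. Property (U) depends only on $\frg_\R$.

\subsection{The algebra $\H(\G)$ and its Casimir element}\label{s:H}
Let $\frg_\R=\fr k_\R+\frp_\R$ be a Cartan decomposition and $\M A_\R N_\R$ a minimal parabolic subgroup. Omitting the subscript indicates complexification. We identify $\fra$ with $\fra^*$ by an invariant form and fix an orthonormal basis $\{\xi_i\}$ of $\fra_\R$. Let $R$ be the system of indivisible restricted roots, $W$ its Weyl group, and $c_\al=\dim\frg_\al+2\dim\frg_{2\al}$. Then $\H$ is generated by $S(\fra)$ and $\C[W]$ subject to
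\[
s_\al\xi-s_\al(\xi)s_\al=c_\al\al(\xi)\qquad(\al\text{ simple},\ \xi\in\fra),
\]
and $X(\nu)=\H\otimes_{S(\fra)}\C_\nu$. Put $T_\xi=\frac12\sum_{\beta>0}c_\beta\beta(\xi)s_\beta$ and $\wt\xi=\xi-T_\xi$. One has
\[
w\wt\xi w^{-1}=\wt{w\xi},\qquad[\wt\xi,\wt\eta]=-[T_\xi,T_\eta].
\]
A Hermitian form is invariant if $W$ acts unitarily and $\wt\xi$ is skew for real $\xi$. Each of $\ol X^\R(\nu)$ and $\ol X(\nu)$ is Hermitian exactly when $-\bar\nu\in W\nu$. We normalize the forms to be positive on the spherical vectors.

By \cite[\S2]{BCT}, $\sum\wt\xi_i^{\,2}=\sum\xi_i^2-\Omega_W$, where
\[
\Omega_W=\sum_iT_{\xi_i}^2=\tfrac14\sum_{\al,\beta>0}c_\al c_\beta(\al,\beta)s_\al s_\beta
\]
is central in $\C[W]$. Write $\omega(\tau)$ for its value on a $W$-type $\tau$.

For an $\H$-module $Y$ and a representation $\tau$ of $W$, set $Y[\tau]=(Y\otimes\tau)^W$, and define
\[
\nabla:Y[\tau]\to Y[\tau\otimes\fra],\qquad\nabla y=\sum_i\wt\xi_iy\otimes\xi_i.
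\]
The constituents $\tau'$ of $\tau\otimes\fra$ are the \emph{neighbours} of $\tau$, and $\nabla_{\tau'}$ denotes the corresponding component of $\nabla$. Suppose $Y=\ol X(\nu)$ is Hermitian and $\nu$ is real. Each $Y[\tau]$ then carries a nondegenerate form, possibly indefinite, whose value on $(y,y)$ we write as $\|y\|^2$. Call $\tau$ \emph{positive} if this form is positive definite or $Y[\tau]=0$. We have
\begin{equation}\label{e:cas}
\nabla^*\nabla=\omega(\tau)-|\nu|^2\quad\text{on }Y[\tau].
\end{equation}

\subsection{Reduction to real parameters}
For dominant $\nu$, the spherical vector generates $X^\R(\nu)$, and $\ol X^\R(\nu)$ is both the image of the long intertwining operator and the socle of $X^\R(w_0\nu)$ \cite{Ko}. The same holds for $\H$. On both sides the long operator is a product of rank one operators. For $\H$ these are given by the elements
\begin{equation}\label{e:rankone}
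(c_\al+xs_\al)/(c_\al+x)\in\C[W],
\end{equation}
with $\al$ simple and $x$ running through the numbers $\langle\nu,\beta^\vee\rangle$, $\beta>0$. The hyperplane $\langle\nu,\beta^\vee\rangle=c_\beta$ will be called the \emph{wall} of $\beta\in R$. The following lemma is standard.

\begin{lemma}\label{l:levi}
Let $L_\R\supset\M A_\R$ be a Levi subgroup with roots $R_L\subset R$. If $\nu$ lies on no wall of a root in $R\setminus R_L$, then $\ol X(\nu)$ is induced from $\ol X_L(\nu)$. If no root of $\frg$ outside $\fr l$ is integral on the infinitesimal character $(\rho(\fr m),\nu)$, then $\ol X^\R(\nu)$ is induced from $\ol X_L^\R(\nu)$.
\end{lemma}

\begin{proof}
Choose a reduced factorization of the long operator in which the roots of $R_L$ come consecutively. The other factors are invertible by hypothesis. So the image has the same $W$- or $\K$-multiplicities as the induced module, of which it is a subquotient.
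\end{proof}

\begin{cor}\label{c:red}
Property (U) holds for $\frg_\R$ if and only if it holds, for real $\nu$, for every simple factor of every Levi subalgebra of $\frg_\R$.
\end{cor}

\begin{proof}
Both parts of the lemma apply to the centralizer $L_\R$ of $\operatorname{Im}\nu$, and every Levi subgroup arises in this way. If $w\nu=-\bar\nu$, then $w\in W_L$, so the inducing modules are Hermitian. An induced form is definite exactly when the inducing form is (for $\H$, see \cite{BM2}).
\end{proof}

\subsection{Single-petaled vectors}
For a restricted root $\al$, let $Z_\al=X_\al+\theta X_\al$, with $X_\al\in(\frg_\R)_\al$ scaled so that $Z_\al$ is conjugate to $i\al^\vee$. Then $\exp(\pi Z_\al/2)$ represents $s_\al$, and $\exp(\pi Z_\al)\in\M$. Let $V$ be a finite-dimensional representation of $\K$. Following Oda \cite{O1}, call $v\in V^{\M}$ \emph{single-petaled} if $Z_\al(Z_\al^2+4)v=0$ for all $\al$, or equivalently
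\begin{equation}\label{e:single}
Z_\al^2v=-2(1-s_\al)v.
\end{equation}
The choice of the $X_\al$ does not matter. Call a $W$-type \emph{petite} if it is realized on single-petaled vectors in some $V$. We use three remarks.
\begin{enumerate}
\item[(P1)] Only eigenvalues of $Z_\al$ in $2i\Z$ contribute to $v\in V^{\M}$. So \eqref{e:single} holds if $v$ lies in a $Z_\al$-stable subspace where all eigenvalues have modulus at most $3$.
\item[(P2)] A tensor product of single-petaled vectors is single-petaled if each $Z_\al$ kills all but at most one factor.
\item[(P3)] If $\tau$ is petite and each $1-s_\al$ has rank at most one on $\tau$, then the constituents of $\wedge^j\tau$ are petite. (For each $\al$, use an eigenbasis of $s_\al$.) This applies to $\fra\subset\frp$.
\end{enumerate}

\begin{lemma}[Barbasch--Vogan, Oda]\label{l:petite}
If $\nu$ is real and $\ol X^\R(\nu)$ is unitary, then every petite $W$-type is positive in $\ol X(\nu)$.
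\end{lemma}

\begin{proof}
Take $\nu$ dominant. The forms on $(X^\R(\nu)\otimes V)^{\K}\simeq V^{\M}$ and on $X(\nu)[\tau]\simeq\tau$ are given by the normalized long operators. On single-petaled vectors each rank one factor for $\G$ acts by \eqref{e:rankone}; see \cite{Ba3,O1,O2}. So the first form restricts to the second.
\end{proof}

\section{Construction of the functors}

\subsection{Proof of Theorem \ref{t:explicit}}
Let $V$ be a representation of $\K$ such that all of $V^{\M}$ is single-petaled. A $\K$-map $b:\frp\to\End V$ gives a natural operator $D_b=\sum_PP\otimes b(P)$ on $(X\otimes V)^{\K}$, where $P$ runs through an orthonormal basis of $\frp_\R$. Similarly a $W$-map $b:\fra\to\End\tau$ gives the operator $\sum\wt\xi_i\otimes b(\xi_i)$ on $Y[\tau]$. Under the isomorphism $\tau\simeq X(\nu)[\tau]$, $v\mapsto\sum w\otimes wv$, the latter becomes
\begin{equation}\label{e:D}
b(\nu)+\tfrac12\sum_{\beta>0}c_\beta\,b(\beta)s_\beta.
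\end{equation}

We claim that $D_b$ on $(X^\R(\nu)\otimes V)^{\K}\simeq V^{\M}$ is given by the same formula. (This is an instance of the radial part formulas of \cite{O2}.) The vector $v$ corresponds to the function $\phi(kan)=a^{-\nu-\rho}kv$. The basis vectors in $\fra_\R$ contribute $b(\nu+\rho)v$. For a unit root vector $X$ of a positive restricted root $\beta$, put $P=(X-\theta X)/\sqrt2$ and $Z=(X+\theta X)/\sqrt2$. Then $(P\phi)(1)=Zv$, $[Z,\beta]=-|\beta|^2P$ and $[Z,P]=\beta$. Equivariance of $b$ gives
\[
2|\beta|^2\,b(P)Z=b(\beta)Z^2-Z^2b(\beta)-|\beta|^2b(\beta).
\]
By \eqref{e:single}, $Z^2=-\frac12|\beta|^2(1-s_\beta)$ on $V^{\M}$. Hence $b(P)Zv=\frac12b(\beta)(s_\beta-1)v$, and summing proves the claim.

In the cases of the theorem, $W$ is $S_2$ or $S_3$ and its types are the $\wedge^j\fra$. As an $\M$-module, $\frp/\fra$ is a sum of inequivalent nontrivial irreducible orthogonal representations. So $(\wedge^j\frp)^{\M}=\wedge^j\fra$ for $j\le\dim\fra$, and these vectors are single-petaled. Write $E=\bigoplus_j\wedge^j\frp\otimes\wedge^j\fra$, with $\K$ acting on the first factors and $W$ on the second. Then $E^{\M}\simeq\C[W]$ as a bimodule.

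The map $y\mapsto\sum wy\otimes w$ identifies any $\H$-module $Y$ with $Y[E^{\M}]$. Under it $W$ acts through the second factors, and $\wt\xi$ becomes the operator attached to
\[
b_\xi(\eta):w\mapsto(\eta,w\xi)\,w.
\]
Every $W$-map $\fra\to\End E^{\M}$ extends to a $\K$-map $\frp\to\End E$. Indeed its components are multiples of exterior multiplication, of contraction, and, for $S_3$, of the product $\fra\otimes\fra\to\fra$ given by the cubic invariant. The last extends by Chevalley's restriction theorem. Extend each $b_{\xi_i}$, and average with the adjoint so that the extension is Hermitian on $\frp_\R$.

By \eqref{e:D}, the operators $D_{b_{\xi_i}}$ and $W$ make $F(X^\R(\nu))=(X^\R(\nu)\otimes E)^{\K}$ into the $\H$-module $X(\nu)$. By naturality and exactness they satisfy the relations of $\H$ on all subquotients of sums of principal series. For dominant $\nu$, $F(\ol X^\R(\nu))$ is a nonzero quotient of $X(\nu)$ which embeds in $X(w_0\nu)$, so it is $\ol X(\nu)$. Finally, an invariant form on $X$, tensored with the inner product of $E$, makes $W$ unitary and each $D_{b_{\xi_i}}$ skew. It is definite if the form on $X$ is. \qed

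\begin{remark}\label{r:G2}
For split $G_2$, no functor $(X\otimes E)^{\K}$ with $W$ acting through $E$ satisfies (1) and (2). Suppose one did. Let $\eps$ be the nontrivial character of $W$ which is trivial on short reflections, and put $V=\Hom_W(\eps,E)$. By (1), $V^{\M}$ is a line. For generic $\nu$ on the wall of a short simple root $\al$, the type $\eps$ occurs in $\ol X(\nu)$, while $\ol X^\R(\nu)$ is induced from a character (Lemma \ref{l:levi}). So $Z_\al$ kills $V^{\M}$. The $Z_\al$ for short $\al$ generate $\fr k$, hence $V^{\K}\ne0$. Then $\eps$ occurs in $F(\C)=\ol X(\rho)$, which is false.
\end{remark}

\subsection{Arbitrary groups}
For general $\G$ we need a second distinguished composition factor of the principal series.

\begin{lemma}\label{l:large}
Each $X^\R(\nu)$ has a composition factor $\Lambda_\nu$ of multiplicity one which occurs in $X^\R(\nu')$ only if $\nu'\in W\nu$, and which is nonspherical whenever $X(\nu)$ is reducible.
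\end{lemma}

\begin{proof}
Let $\frg_0$ be generated by $\fra$ and the $X_\al,\theta X_\al$ with $\al$ simple. It is reductive, with Cartan subalgebra $\fra$ and Weyl group $W$ \cite{KR}. Complete $f=i\sum\theta X_\al$ to a principal triple $(e,h,f)$ of $\frg_0$ with $h\in\fra$. Then $\psi=(f,\cdot)$ is a nondegenerate unitary character of $\fr n_\R$. Let $\Wh(X)$ be the space of continuous $\psi$-Whittaker functionals on the smooth globalization of $X$. By \cite[\S\S6, 8]{CHM}, $\Wh$ is exact, and $\Wh(X^\R(\nu))$ is spanned by one distribution, whose restriction to the open Bruhat cell is given by $\psi$. So exactly one composition factor $\Lambda_\nu$ has $\Wh\ne0$, and it occurs once. It depends only on $W\nu$.

If $X(\nu)$ is reducible, then $\nu$ lies on a wall. So $\ol X^\R(\nu)$ is a subquotient of a module induced from a character of a nonminimal parabolic subgroup, and its Gelfand--Kirillov dimension is less than $\dim\fr n$. By \cite{Ma} it has no Whittaker functional.

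It remains to recover $W\nu$ from $\Lambda_\nu$. The algebra $\mathcal W=(U(\frg)\otimes_{U(\fr n)}\C_\psi)^{\fr n}$ acts naturally on $\Wh(X)$. Represent $u\in\mathcal W$ in $U(\fr m+\fra+\ol{\fr n})$, and evaluate at the point of the open cell fixed by $\M A_\R\ol N_\R$. This shows that $u$ acts on $\Wh(\Lambda_\nu)$ by a polynomial $p_u(\nu)$, equal to the projection of $u$ to $S(\fra)$ up to a sign, a shift, and $w_0$ in the variable. It is $W$-invariant because $\Lambda_\nu$ depends only on $W\nu$.

For the Kazhdan filtration,
\[
\operatorname{gr}\mathcal W=\C[f+\fr m+\fra+\fr n]^N=\C[f+\frg^e]
\]
by \cite{GG}, and the leading term of the projection of $u$ is the restriction of its symbol to $f+\fra$. By Kostant's slice theorem for $\frg_0$, the map $f+\fra\to f+\frg^e$ given by $N$-conjugation identifies $\fra/W$ with the closed subspace $f+\frg_0^e$. Hence the leading terms exhaust $S(\fra)^W$. By induction on degree so do the $p_u$, and they separate $W$-orbits.
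\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{t:main}]
Choose a dominant $\nu$ in each $W$-orbit. Since $\HC(\G)$ is a finite length category with finite-dimensional Hom spaces, $\ol X^\R(\nu)$ and $\Lambda_\nu$ have projective covers $P$ and $P'$ in its pro-completion. The functors $S=\Hom(P,\cdot)$ and $S'=\Hom(P',\cdot)$ are exact, and their dimensions count these two composition factors. As $X^\R(\nu)$ is a quotient of $P$, a nonzero map $P'\to X^\R(\nu)$ lifts to $P$. This gives a natural transformation $\eta:S\to S'$ which is an isomorphism of lines on $X^\R(\nu)$.

Let $J=\ker(X(\nu)\to\ol X(\nu))$, and let $F_\nu(X)$ be the cokernel of
\[
J\otimes S(X)\longrightarrow\bigl(X(\nu)\otimes S(X)\bigr)\oplus\bigl(J\otimes S'(X)\bigr),\qquad j\otimes s\mapsto(j\otimes s,\,-j\otimes\eta s).
\]
This map is injective, so $F_\nu$ is exact. By Lemma \ref{l:large},
\[
F_\nu(X^\R(\nu))\simeq X(\nu),\qquad F_\nu(\ol X^\R(\nu))\simeq\ol X(\nu),\qquad F_\nu(X^\R(\nu'))=0\quad(\nu'\notin W\nu).
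\]
For each $X$ only finitely many $F_\nu(X)$ are nonzero. So $F=\bigoplus F_\nu$ satisfies (1) and (2).
\end{proof}

Any exact functor satisfying (1) and (2) sends $\ol X^\R(\nu)$ to an irreducible quotient of $X(\nu)$, hence to $\ol X(\nu)$. Thus (a) and (b) are both equivalent to (U). The next two sections prove that (U) is equivalent to (c).

\section{Preservation of unitarity}\label{s:pos}

Condition (c) passes to Levi subalgebras. By Corollary \ref{c:red}, to prove that (c) implies (U) we may take $\frg_\R$ simple and $\nu$ real.

\subsection{Restricted root systems other than $F_4$}
For $\fr{sl}(n,\R)$, $\fr{su}(p,q)$, $\fr{so}(p,q)$ and $\fr{sp}(2n,\R)$, (U) follows from \cite{CT}. This includes $\fr{so}^*(6)$ and $\fr{so}^*(8)$. For split $G_2$, $E_6$, $E_7$ and $E_8$, positivity of the relevant $W$-types implies unitarity of $\ol X(\nu)$, and these types are petite \cite[\S1.7]{BCP}.

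For $\fr{sl}(n,\C)$ and $\fr{sl}(n,\bbH)$ the parameter $c$ equals $2$ and $4$. By \cite{Vo}, in the form of \cite[Theorem 1.1]{BR}, a real unitary spherical parameter is a concatenation of strings $\rho_k=\frac c2(k-1,k-3,\dots,1-k)$ and of pairs $\rho_k\pm(x,\dots,x)$ with $0<x<c/2$. These are unitary for $\H$ by \cite{Ta,BM1,BM2}.

In real rank one and for $\fr e_{6(-26)}$, all $W$-types are exterior powers of $\fra$, so Lemma \ref{l:petite} gives (U).

The algebras $\fr{so}^*(12)$ and $\fr e_{7(-25)}$ are Hermitian of tube type, with $R=C_3$. With suitable signs, each of the three $Z_\al$ with $\al$ long has eigenvalues $2i,0,0$ on the projection $\fra^+$ of $\fra$ to $\frp^+$. The cubic norm spans a character $\delta\subset S^3\frp^+$ of $\K$. It is trivial on $\M$, the long $Z_\al$ act on it by $2i$, and the short ones by $0$. Therefore $\wedge^j\fra^+$ and $\wedge^j\fra^+\otimes\delta^{-1}$, for $0\le j\le3$, consist of single-petaled vectors. They give eight of the ten $W$-types. The span of the long $Z_\al$ in $\fr k^{\M}$ is single-petaled and contains a two-dimensional type. By (P2) its twist by $\delta$ gives the last type. Again Lemma \ref{l:petite} applies.

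There remain $\fr f_{4(4)}$, $\fr e_{6(2)}$ and $\fr e_{7(-5)}$.

\subsection{Petite types for $F_4$}
Let $R=F_4$, with $c=1$ on the long roots $\pm e_i\pm e_j$ and $c=m$ on the short roots. The values $m=1,2,4,8$ correspond to $\fr f_{4(4)}$, $\fr e_{6(2)}$, $\fr e_{7(-5)}$, $\fr e_{8(-24)}$.

There is a surjection $W\to S_3\times S_3$ sending long reflections to transpositions in the first factor and short ones to transpositions in the second. Let $\eps_l,\mathbf2_l$ and $\eps_s,\mathbf2_s$ be the sign and the two-dimensional type of the two factors. We write tensor products by juxtaposition and put
\[
\mathbf4=\fra,\quad\mathbf6=\wedge^2\fra,\quad\mathbf9=S^2\fra/\C,\quad\sigma_0=\mathbf2_l\mathbf2_s,\quad\mathbf8_l=\mathbf4\,\mathbf2_l,\quad\mathbf8_s=\mathbf4\,\mathbf2_s,\quad\mathbf{16}=\mathbf4\sigma_0.
\]
Let $\sigma$ run through the nine types of $S_3\times S_3$ and $\chi$ through its four characters. The twenty-five $W$-types \cite{Ca} are
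\[
\sigma,\qquad\mathbf4\sigma,\qquad\mathbf9\chi,\qquad\mathbf6,\qquad\mathbf6'=\mathbf6\eps_l=\mathbf6\eps_s,\qquad\mathbf{12}=\mathbf6\,\mathbf2_l=\mathbf6\,\mathbf2_s.
\]
All pairs of neighbours can be read off from
\begin{gather*}
\mathbf4\sigma\otimes\fra=\sigma+\mathbf6\sigma+\mathbf9\sigma,\qquad\mathbf6\sigma_0=\mathbf6+\mathbf6'+\mathbf{12},\\
\mathbf9\,\mathbf2_l=\mathbf9+\mathbf9\eps_l,\qquad\mathbf9\,\mathbf2_s=\mathbf9+\mathbf9\eps_s,
\end{gather*}
and each occurs with multiplicity one.

\begin{prop}\label{p:F4petite}
For $m=1,2,4$, the types $\sigma$, $\wedge^j\fra$, $\mathbf8_l$, $\mathbf8_s$, $\mathbf9$, $\mathbf{12}$ and $\mathbf{16}$ are petite.
\end{prop}

\begin{proof}
The algebras $\fr f_{4(4)}\subset\fr e_{6(2)}\subset\fr e_{7(-5)}$ share $\fra$, so it suffices to treat the largest. We recall its structure. Here $\fr k_\R=\fr{su}(U_0)+\fr{so}(12)$ and $\frp=U_0\otimes S^+$, where $S^\pm$ are the half-spin modules. We have $\C^{12}=\bigoplus_{j=1}^3U_j\otimes U_j'$ and $\fr m_\R=\bigoplus\fr{su}(U_j')$, all the spaces $U_j,U'_j$ being two-dimensional. The group $\M$ is generated by its identity component and the $\exp\pi Z_\al$ with $\al$ long.

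The long roots generate $\fr{so}(4,4)$, with compact part $\bigoplus_{j=0}^3\fr{su}(U_j)$ and noncompact part $U_0U_1U_2U_3$. A long $Z_\al$ has eigenvalues $\pm i/2$ on each $U_j$. Its projection to $\fr{su}(U_0)$ lies on one of three orthogonal axes, so $\M$ acts on $S^2U_0$ through the Klein four-group. A short $Z_\al$ lies in $\fr{so}(12)$. It interchanges two summands of $\C^{12}$, kills the third, and has eigenvalues $\pm i$ with multiplicity four.

\emph{The types $\sigma$.} We have $(S^4U_0)^{\M}=\mathbf2_l$. The traceless combinations of the three projections $\Pi_j\in\End\C^{12}$ afford $\mathbf2_s$. Both are single-petaled by (P1). The first is killed by the short $Z_\al$ and the second by the long ones. Now (P2) and (P3) give all $\sigma$, and (P3) gives $\wedge^j\fra$.

\emph{The types $\mathbf8_l,\mathbf8_s,\mathbf{16}$.} Let $V=S^aU_0\otimes\C^{12}\otimes S^-$ with $a=1$ or $3$. Then $V^{\fr m}$ is a multiple of $S^aU_0\otimes U_1U_2U_3$. So (P1) applies, on $V^{\fr m}$ for long roots and on $V$ for short roots. Contraction with a nonzero element of $\mathbf2_l$ is an injection $U_0\to S^3U_0$, since that element is not a fourth power. For invertible $A\in\End\C^{12}$, such as $1$ or $\Pi_1+\Pi_2-2\Pi_3$, Clifford multiplication by an orthonormal basis $\{u_k\}$ gives an injection
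\[
S^+\to\C^{12}\otimes S^-,\qquad s\mapsto\textstyle\sum Au_k\otimes u_ks.
\]
Applying these maps to $\fra\subset U_0\otimes S^+$ gives nonzero $W$-maps from $\mathbf8_l$, $\mathbf8_s$ and $\mathbf{16}$ into the spaces $V^{\M}$.

\emph{The type $\mathbf9$.} The module $V=S^2U_0\otimes\wedge^2\C^{12}$ is a quotient of $S^2\frp$, and (P1) applies to it. The image of $S^2\fra$ is nonzero, because the $\K$-translates of $S^2\fra$ span $S^2\frp$. A $W$-fixed single-petaled vector is $\K$-fixed, so the image is $\mathbf9$.

\emph{The type $\mathbf{12}$.} Let $V=S^2U_0\otimes\wedge^4\C^{12}$. Then
\[
V^{\fr m}=S^2U_0\otimes\Bigl(\C^3\oplus\bigoplus_{1\le j<k\le3}S^2U_j\otimes S^2U_k\Bigr),
\]
so (P1) applies to long roots. For a short root we must rule out the eigenvalues $\pm4i$. Each of these eigenspaces is $S^2U_0$ tensored with a line. The centralizer of $Z_\al$ in $\M$ acts on the line by its determinant on some $U_j\otimes U_j'$, hence trivially. It still maps onto the Klein group, because the identity component of $\M$ is transitive on the unit sphere of $(\frg_\R)_\al$. So it fixes no nonzero vector in these eigenspaces, and $V^{\M}$ is single-petaled.

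Next, $\wedge^2(U_0U_1U_2U_3)$ is the sum of the four $S^2U_j$ and of their four triple products. As $\fra$ is abelian, $\wedge^2\fra$ lies in the sum of the triple products. It has a nonzero component in each, since automorphisms of $\fr{so}(4,4)$ preserving $\fra$ permute them transitively. Since $\wedge^2S^+=\C\oplus\wedge^4\C^{12}$, there is a projection $\wedge^2\frp\to V$ which is injective on the three triple products involving $U_0$. The derivation $\Pi_1-\Pi_2$ acts by $2$ on $S^2U_1\otimes S^2U_3$. So the action of $\mathbf2_s$ by derivations gives a nonzero $W$-map $\mathbf{12}=\mathbf6\,\mathbf2_s\to V^{\M}$.
\end{proof}

\subsection{An analogue of Kuga's lemma}
Let $a_l,a_s,b$ be the values of $\operatorname{tr}\tau/\dim\tau$ on Coxeter elements of a long $A_2$, a short $A_2$, and a $B_2$. Grouping the terms of $\Omega_W$, and using $\omega(1)=|\rho|^2=14+18m+7m^2$, we find
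\[
\omega(\tau)=6+8a_l+m^2(3+4a_s)+18mb.
\]
In the rest of this section $\eps$ stands for $\eps_l$ or $\eps_s$. Then
\begin{equation}\label{e:omega}
\begin{aligned}
\omega(\sigma_0)&=2+m^2=:\kappa,&\omega(\mathbf2_l\chi)&=2+7m^2,\\
\omega(\mathbf2_s\chi)&=14+m^2,&\omega(\eps)&=\kappa+6(m-1)(m-2),\\
\omega(\mathbf4\eps)&=\tfrac12(\omega(\eps)+\kappa),\qquad&\omega(\mathbf9\chi)&=6+3m^2\pm2m>\kappa.
\end{aligned}
\end{equation}
Put $C^j(\sigma)=Y[\sigma\otimes\wedge^j\fra]$, with operators $d=\sum\wt\xi_i\otimes(\xi_i\wedge\cdot)$ and $d^*=-\sum\wt\xi_i\otimes\iota(\xi_i)$. This is a Koszul complex of the kind used in \cite{Ch} to compute Ext groups.

\begin{lemma}\label{l:kuga}
If $Y$ is a subquotient of $X(\nu)$, then $d^2=(d^*)^2=0$ and $dd^*+d^*d=\omega(\sigma)-(\nu,\nu)$ on $C^\bullet(\sigma)$.
\end{lemma}

\begin{proof}
We have $d^2=-\frac14\sum c_\al c_\beta\,s_\al s_\beta\otimes(\al\wedge\beta\wedge\cdot)$. On $W$-invariants, the action of $s_\al s_\beta$ on $Y$ equals that of $s_\beta s_\al$ on $\sigma\otimes\wedge\fra$. Also $\al\wedge\beta\wedge s_\beta s_\al z=\al\wedge\beta\wedge z$. So $d^2$ is given by a $W$-invariant element of $\End\sigma\otimes\wedge^2\fra$. The only such element is $0$, since $\mathbf6$ does not factor through $S_3\times S_3$. The proof for $d^*$ is dual.

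Expanding $dd^*+d^*d$ gives $-\sum\wt\xi_i^{\,2}$ plus terms involving the commutators $[\wt\xi_i,\wt\xi_j]\in\C[W]$. Hence it equals $B-(\nu,\nu)$, where $B$ is a $W$-endomorphism of $\sigma\otimes\wedge\fra$ independent of $Y$. It commutes with $d$. For $Y=X(\nu)$, \eqref{e:D} shows that $d$ is $\nu\wedge\cdot$ plus a constant operator. So $B$ commutes with all exterior multiplications. It equals $\omega(\sigma)$ in degree zero, hence in every degree.
\end{proof}

\subsection{Positivity of the remaining types}
Together with Lemma \ref{l:petite} and Proposition \ref{p:F4petite}, the next result completes the proof that (c) implies (U).

\begin{prop}
Let $m\in\{1,2,4\}$, let $\nu$ be real, and put $Y=\ol X(\nu)$. If the types listed in Proposition \ref{p:F4petite} are positive, then $Y$ is unitary.
\end{prop}

\begin{proof}
Both $C^1(\sigma_0)$ and $C^3(\sigma_0)$ are copies of $Y[\mathbf{16}]$. So for $y\in C^2(\sigma_0)=Y[\mathbf6+\mathbf6'+\mathbf{12}]$, Lemma \ref{l:kuga} gives
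\begin{equation}\label{e:key}
(\kappa-|\nu|^2)\|y\|^2=\|dy\|^2+\|d^*y\|^2\ge0.
\end{equation}

\emph{Case $|\nu|^2<\kappa$.} By \eqref{e:key}, $\mathbf6'$ is positive. Since $\omega(\sigma)\ge\kappa$ for all $\sigma$, Lemma \ref{l:kuga} in degree one shows that every $\mathbf4\sigma$ is positive. Then \eqref{e:cas} shows that every $\mathbf9\chi$ is positive.

\emph{Case $|\nu|^2>\kappa$.} Since $\mathbf{12}$ is positive, \eqref{e:key} forces $Y[\mathbf{12}]=0$. Filter $Y$ by degree starting from the spherical vector, so that $Y\simeq S(\fra)/I$ as a $W$-module for a $W$-stable graded ideal $I$.

The restrictions to $W(B_2)$ of $\mathbf6$, $\mathbf{12}$, $\mathbf{16}$, $\mathbf9\eps_l$ and $\mathbf9\eps_s$ all contain the sign character. The type $\mathbf{12}$ occurs in $S^4\fra$ (it is $\phi_{12,4}$ in \cite{Ca}). That copy must contain the product $\pi$ of the four positive roots of $B_2$, so $\pi\in I$. Every polynomial which is alternating for $W(B_2)$ is a multiple of $\pi$. Thus none of these five types occurs in $Y$. But they are the only neighbours of the set
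\[
\{1,\ \mathbf4,\ \mathbf9,\ \mathbf8_l,\ \mathbf8_s,\ \mathbf2_l,\ \mathbf2_s\}
\]
which lie outside it. Since the spherical vector generates $Y$, only these seven types occur, and they are positive.

\emph{Case $|\nu|^2=\kappa$.} Lemma \ref{l:kuga} in degree one shows that $\mathbf4\sigma$ is positive when $\dim\sigma=2$. By \eqref{e:key}, $d^*$ vanishes on $C^2(\sigma_0)$, so $\nabla_{\mathbf{16}}$ vanishes on $Y[\mathbf6']$.

Let $N_\eps$ be the kernel of $d^*$ on $C^1(\eps)=Y[\mathbf4\eps]$. Take $y\in N_\eps$, so that $\nabla_\eps y=0$, and put $u=\nabla_{\mathbf9\eps}y$. On $C^1(\eps)$ we have $d^*d=2\nabla_{\mathbf6'}^*\nabla_{\mathbf6'}$. So \eqref{e:cas}, Lemma \ref{l:kuga} and \eqref{e:omega} give
\[
\nabla_{\mathbf9\eps}^*u=\Bigl(\omega(\mathbf4\eps)-\kappa-\tfrac12\bigl(\omega(\eps)-\kappa\bigr)\Bigr)y=0.
\]
Hence $\|u\|^2=0$ and $\nabla_{\mathbf4\eps}u=0$. By \eqref{e:cas}, $\|\nabla u\|^2=0$. The neighbours of $\mathbf9\eps$ other than $\mathbf4\eps$ have dimension $8$ or $16$ and are positive. Thus $\nabla u=0$, and $u=0$ by \eqref{e:cas}.

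So $\nabla$ maps $N_\eps$ into $Y[\mathbf6']$. Since $(d^*)^2=0$, it maps $Y[\mathbf6']$ into $N_{\eps_l}\oplus N_{\eps_s}$. These three multiplicity spaces therefore define a submodule of $Y$ without a spherical vector, and they all vanish. For $0\ne y\in C^1(\eps)$ we now have
\[
(\omega(\eps)-\kappa)\|y\|^2=\|d^*y\|^2>0,
\]
so $\mathbf4\eps$ is positive. Finally \eqref{e:cas} shows that every $\mathbf9\chi$ is positive.
\end{proof}

\section{Failure of unitarity}\label{s:neg}

If (c) fails, some Levi subalgebra of $\frg_\R$ has one of the simple factors
\begin{gather*}
\fr{sp}(4,\C),\quad\fr{sp}(p,2)\ (p\ge2),\quad\fr{so}(8,\C),\quad\frg_2(\C),\\
\fr{so}^*(10),\quad\fr e_{6(-14)},\quad\fr{so}^*(16),\quad\fr e_{8(-24)}.
\end{gather*}
By Corollary \ref{c:red} it suffices to disprove (U) for these.

\subsection{A nonunitarity test for $\H$}
Write $\rho_L=\frac12\sum c_\al\al$, the sum being over the positive roots in $R_L$.

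\begin{lemma}\label{l:test}
Let $\nu\in\rho_L+R_L^\perp$ be real, and suppose that it lies on no wall of a root outside $R_L$. If a $W$-type $\tau$ has a nonzero $W_L$-fixed vector and $\omega(\tau)<|\nu|^2$, then $\ol X(\nu)$ is not unitary.
\end{lemma}

\begin{proof}
By Lemma \ref{l:levi}, $\ol X(\nu)$ restricts to $\Ind_{W_L}^W1$, which contains $\tau$. Apply \eqref{e:cas}.
\end{proof}

We need the following values of $\omega$. For a character $\chi$ of $W$,
\[
\omega(\chi)=\bigl|\tfrac12\textstyle\sum_{\al>0}c_\al\chi(s_\al)\al\bigr|^2.
\]
For $\fr{sp}(4,\C)$, $\fr{sp}(p,2)$, $\fr{so}^*(10)$ and $\fr e_{6(-14)}$, the group $W$ has type $B_2$ and $\rho=(a+b,b)$, where respectively
\[
(a,b)=(2,2),\quad(4,2p-1),\quad(4,3),\quad(6,5).
\]
The walls are $\pm\nu_1\pm\nu_2=a$ and $\pm\nu_i=b$. Each reflection lies in the kernel of a character $\chi$ with
\begin{equation}\label{e:B2}
\omega(\chi)=(a-b)^2+b^2.
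\end{equation}

For $\fr{so}(8,\C)$ and $\fr{so}^*(16)$ we have $\rho=(6,4,2,0)$ and $\rho=(13,9,5,1)$. Let $\tau_{22}$ be the pullback to $W$ of the two-dimensional type of $S_4$. On it $T_{e_i}$ acts by $2J_i$ and by $1+4J_i$ respectively, where $J_i=\sum_{j>i}(ij)$. The joint eigenvalues of these Jucys--Murphy elements are rearrangements of $0,0,1,-1$. So $\omega(\tau_{22})$ equals $8$ and $36$ respectively.

\subsection{Complex groups and $\fr{sp}(p,2)$}
Embed $Sp(4,\C)$ and $Sp(p,2)$ in the real symplectic groups of $\C^4$ and $\bbH^{p+2}$. In the oscillator representation the $\K$-fixed vectors are the multiples of the Gaussian, since $\K$ has no nonconstant invariant holomorphic polynomial on $\C^4$ or $\C^{2p}\oplus\C^4$. So the Gaussian generates an irreducible unitary spherical representation of $\G$. Its matrix coefficient on $A_\R$ is $(\cosh t_1\cosh t_2)^{-a/2}$. The leading exponent shows that its parameter is
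\[
\nu=\rho-(a/2,a/2)=(b+a/2,\ b-a/2).
\]
As $2b>a$, the only wall through $\nu$ is $\nu_1-\nu_2=a$, and $|\nu|^2=2b^2+a^2/2$ exceeds \eqref{e:B2}. By Lemma \ref{l:test}, (U) fails.

For $\fr{so}(8,\C)$ take $\nu=(3,2,1,0)$. This is the parameter of the spherical unipotent representation attached to the orbit $(3,2,2,1)$, which is unitary by \cite{Ba1}; see \cite[\S2]{Ba4}. It lies only on the walls of $e_1-e_3$ and $e_2\pm e_4$, which form a Levi subsystem $3A_1$. The type $\tau_{22}$ has a vector fixed by $(13)$ and $(24)$, and $|\nu|^2=14>8$.

For $\frg_2(\C)$ use coordinates with $\nu_1+\nu_2+\nu_3=0$ and $\rho=(6,-2,-4)$. The walls are $\nu_i-\nu_j=2$ for short roots and $\pm\nu_i=2$ for long roots. The minimal representation is spherical and unitary \cite{Du}, with $\nu=\frac23(5,-1,-4)$. It lies on exactly one wall, that of a short root. The nontrivial character which is trivial on short reflections has $\omega=8$, while $|\nu|^2=56/3$. So (U) fails in both cases.

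\subsection{Degenerate complementary series}
For the last four algebras, let $Q_\R=L_\R U_\R$ be the maximal parabolic subgroup whose complexified Levi factor is listed in Table \ref{t:deg}, and let $\varpi$ be the corresponding fundamental weight of $\frg$. Let $I(t)$ be the spherical degenerate principal series induced from $Q_\R$ with infinitesimal character $\lambda_t=\rho(\fr l)+t\varpi/2$. Its spherical subquotient is $\ol X^\R(\nu_t)$.

\begin{table}[h]
\caption{Four degenerate principal series.}\label{t:deg}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$\frg_\R$&$\fr l$&$\nu_t$&$\mathcal O$&$\mathcal O_1^\vee$&$\tau$&$\omega(\tau)$\\ \hline
$\fr{so}^*(10)$&$A_1+D_3$&$(t,3)$&$(3^2,1^4)$&$(5,3,1,1)$&$\chi$&$10$\\
$\fr e_{6(-14)}$&$A_5$&$(t,5)$&$A_2$&$E_6(a_3)$&$\chi$&$26$\\
$\fr{so}^*(16)$&$A_3+D_4$&$(t+2,t-2,5,1)$&$(3^4,1^4)$&$(7,5,3,1)$&$\tau_{22}$&$36$\\
$\fr e_{8(-24)}$&$D_7$&$(t,6,5,4)$&$2A_2$&$E_8(a_5)$&$\mathbf2_s$&$78$\\ \hline
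\end{tabular}
\end{table}

In the first two rows $Q_\R$ is a Heisenberg parabolic subgroup, and the complementary series was determined by Zhang \cite{Zh} by another method.

\begin{prop}\label{p:cs}
For $0\le t<2$, the representation $I(t)$ is irreducible and unitary.
\end{prop}

\begin{proof}
The value of $\lambda_t$ on the coroot of a root in $\fr u$ lies in $t/2+\frac12\Z$ or in $t+\Z$. So $I(t)$ is irreducible for $t\notin\Z$ by Lemma \ref{l:levi}.

Let $\mathcal O$ be the Richardson orbit of $Q$. It is the even orbit with neutral element $2\varpi^\vee$, so the centralizer of an element of $\mathcal O\cap\fr u$ is contained in $Q$. In each of the four cases $\mathcal O\cap\frg_\R$ is a single $\G$-orbit \cite[\S\S9.3, 9.6]{CM}. By \cite[Corollary 5.0.10]{Ba2}, the wave front cycle of a representation induced from a character of $Q_\R$ is the sum of the real orbits in $\mathcal O$ meeting $\fr u_\R$. The coefficient of each is the ratio of the orders of the component groups of the centralizers in $\G$ and in $Q_\R$. By \cite{SV}, the associated cycle of $I(t)$ is therefore one orbit with multiplicity one. Hence $I(t)$ has exactly one composition factor of Gelfand--Kirillov dimension $\frac12\dim\mathcal O$.

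Now let $t=0$ or $1$. Then $2\lambda_t$ is the neutral element of a nilpotent orbit $\mathcal O_t^\vee$ in the dual Lie algebra. The orbit $\mathcal O_0^\vee$ is regular in $\fr l^\vee$, so its Barbasch--Vogan dual is $\mathcal O$. In the four rows, $\lambda_1$ is conjugate to
\[
(2,1,1,0,0),\quad\rho(A_5+A_1),\quad(3,2,2,1,1,1,0,0),\quad(6,5,4,3,2,1,1,0).
\]
So $\mathcal O^\vee_1$ is as in the table, and its dual is again $\mathcal O$ (\cite[\S6.3]{CM}, \cite[\S13.4]{Ca}). By \cite[Corollary A3]{BV}, the maximal ideal of $U(\frg)$ with infinitesimal character $\lambda_t$ has as associated variety the closure of the dual of $\mathcal O_t^\vee$. Thus every composition factor of $I(t)$ has Gelfand--Kirillov dimension at least $\frac12\dim\mathcal O$, and $I(t)$ is irreducible.

Since $-1\in W$, each $I(t)=\ol X^\R(\nu_t)$ with $0\le t<2$ is Hermitian. The normalized form is nondegenerate, varies continuously with $t$, and is positive at $t=0$. So it is positive throughout.
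\end{proof}

In each row of Table \ref{t:deg} the type $\tau$ has a nonzero $W_L$-fixed vector. The last column, which comes from \eqref{e:B2}, the computation following it, and \eqref{e:omega}, shows that $\omega(\tau)=|\nu_1|^2$. For generic $t\in(1,2)$, Lemma \ref{l:test} shows that $\ol X(\nu_t)$ is not unitary, whereas $\ol X^\R(\nu_t)$ is unitary by Proposition \ref{p:cs}. So (U) implies (c), and Theorem \ref{t:main} is proved. \qed

\end{document}
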